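\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theorem}[lemma]{THEOREM}
\newtheorem{remark}[lemma]{REMARK}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\Si}{{\mathfrak S_1}}
\newcommand{\Sii}{{\mathfrak S_2}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Analysis of Stabilised Domain Integral Equations for the Calder\'on Problem with Non-smooth Coefficient on Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Domain integral equations based on an exponentially growing parametrix are formulated for the stationary diffusion equation with a non-smooth scalar coefficient. They are applied to the Calder\'on problem on a bounded Lipschitz domain in $\R^n$. The equations are stabilised by finite-dimensional perturbations, whose rank is shown to be negligible compared with the number of available incident waves. It follows that, for every $n\ge3$, the Dirichlet-to-Neumann map determines any coefficient in $H^1$ that is bounded and bounded away from zero. This proves Brown's $W^{1,n}$ conjecture and lowers its integrability exponent from $n$ to $2$. For $n\ge4$, uniqueness is also proved for coefficients that are H\"older continuous with exponent $5/6$.
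\end{abstract}

\section{Introduction}

Electrical impedance tomography and related imaging methods seek the coefficient $a$ of the equation $\nabla\cdot(a\nabla u)=0$ in a body from the Dirichlet and Neumann data of its solutions. Calder\'on \cite{Cal} asked whether these data determine $a$. In the plane the answer is positive for all measurable coefficients that are bounded and bounded away from zero \cite{AP}. In dimensions $n\ge3$ uniqueness was proved for smooth coefficients in \cite{SU}, and it has been a long-standing question how little smoothness is needed.

In \cite{Br96,PPU,BT} the smoothness was reduced to about $3/2$ derivatives. Haberman and Tataru \cite{HT} reached $C^1$ coefficients, and Caro and Rogers \cite{CR} reached all Lipschitz coefficients. Brown's conjecture (see \cite{BT,Hab}) asks for uniqueness in $W^{1,p}$, $p\ge n$, for coefficients with positive upper and lower bounds. Haberman \cite{Hab} proved it for $n=3,4$. For $n\ge5$ the results with finite $p$ in \cite{Hab,HKL,PV} need more than one derivative. The recent preprint \cite{Hol} obtains uniqueness in three dimensions for $C^{0,\alpha}$ coefficients with $\alpha$ above a threshold $\alpha_*>3/4$, and asks whether $\alpha>1/2$ suffices.

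The usual proofs construct exponentially growing solutions by inverting an integral operator with a large parameter $\tau$. This requires a remainder operator to be small in norm, or a Carleman estimate in its place. Neither is available for a coefficient that is only in $H^1\cap L_\infty$.

We avoid this difficulty by a method resembling the one that Mikhailov \cite{Mik} used for direct boundary value problems. There the coefficient is factored out of the potentials, and the resulting operator is split into an invertible part and a compact remainder. A non-invertible operator is then stabilised by a finite-dimensional perturbation, and the solution of the stabilised equation solves the original one if finitely many linear conditions hold \cite[Section 6.3 and Theorem 7.4]{Mik}. Here we count the analogous conditions. There are effectively $\tau^{n-2}$ independent incident waves, while only $o(\tau^{n-2})$ conditions are needed. The waves that are lost do not affect a normalised trace, and this trace determines the coefficient. We obtain uniqueness in $H^1\cap L_\infty$ for all $n\ge3$, and in $C^{0,5/6}$ for all $n\ge4$. To our knowledge the first result is new in every dimension $n\ge3$, and the second is the first uniqueness theorem for a H\"older exponent below one in dimensions $n\ge4$.

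Several ingredients are taken from other work. The growing solutions and their scattering amplitude go back to \cite{Fad,SU,Nach,Nov}. The space $X$ below, and averaging over the large parameter, come from \cite{HT}. The rank estimate in Section~\ref{S5} rests on Cwikel's theorem \cite{Cw}. Spectral constraints, a trace error of order $\tau^{3-4\alpha}$ and a stepwise gain of regularity already occur in the three-dimensional work \cite{Hol}, and we use devices of the same kind.

\section{Spaces, co-normal derivatives and the inverse problem}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded Lipschitz domain with trace operator $\gamma^+$, and let $a$ be measurable with
\begin{equation}\label{ell}
0<a_{\min}\le a(x)\le a_{\max}<\infty\quad\mbox{for almost every }x\in\Omega .
\end{equation}
If $u\in H^1(\Omega)$ solves $\nabla\cdot(a\nabla u)=0$, its generalised co-normal derivative $T_a^+u\in H^{-1/2}(\partial\Omega)$ is defined by the first Green identity,
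\begin{equation}\label{green}
\langle T_a^+u,\gamma^+v\rangle_{\partial\Omega}=\int_\Omega a\nabla u\cdot\nabla v\,dx\qquad\forall\,v\in H^1(\Omega).
\end{equation}
The Dirichlet-to-Neumann map is $\Lambda_a:\gamma^+u\mapsto T_a^+u$. Our results are the following.

\begin{theorem}\label{TA}
Let $n\ge3$ and let $a_1,a_2\in H^1(\Omega)$ satisfy \eqref{ell}. If $\Lambda_{a_1}=\Lambda_{a_2}$, then $a_1=a_2$.
\end{theorem}

\begin{theorem}\label{TB}
Let $n\ge4$ and let $a_1,a_2\in C^{0,5/6}(\ov\Omega)$ satisfy \eqref{ell}. If $\Lambda_{a_1}=\Lambda_{a_2}$, then $a_1=a_2$.
\end{theorem}

Theorem~\ref{TA} covers $W^{1,p}(\Omega)$ for every $p\ge2$, and the coefficients in it may be discontinuous.

After scaling, $\ov\Omega$ lies in the open unit ball. By Brown's theorem \cite{Br01}, on a Lipschitz domain $\Lambda_a$ determines the trace of $a$ if \eqref{ell} holds and $a\in W^{1,1}(\Omega)$ or $a\in C(\ov\Omega)$. Hence the functions $\sigma_j:=\frac12\log a_j$ have the same trace. We extend $\sigma_1$ to $\R^n$ with compact support in the unit ball, within the class $H^1\cap L_\infty$ or $C^{0,5/6}$ respectively. We extend $\sigma_2$ by the same values outside $\Omega$, and it stays in the same class. From now on $a_j=e^{2\sigma_j}$ in $\R^n$, and
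\[
m:=\sigma_1-\sigma_2,\qquad \sigma_+:=\sigma_1+\sigma_2 .
\]
The index $j$ is omitted when we treat one coefficient.

We write $\hat f(\eta)=\int e^{-ix\cdot\eta}f\,dx$ and $e_\xi(x)=e^{i\xi\cdot x}$, and $\|\cdot\|_q$ is the norm of $L_q(\R^n)$. The trace norm and the Hilbert--Schmidt norm are $\|\cdot\|_\Si$ and $\|\cdot\|_\Sii$, so that $\|A_1A_2\|_\Si\le\|A_1\|_\Sii\|A_2\|_\Sii$. Constants implied by $\lesssim$ are independent of the parameters $\tau$, $b$, $\lambda$, $K$ introduced below. The symbol $o(\cdot)$ refers to $\tau\to\infty$ and is uniform in $b$.

\section{Parametrix and potential type operators}

Fix an even function $\varrho\ge0$ in $C_0^\infty(\{|x|<1\})$ with integral one. For large $\tau$ put
\[
\sigma_\tau:=\sigma*\tau^n\varrho(\tau\,\cdot),\qquad h:=\sigma-\sigma_\tau,\qquad F:=\nabla\sigma_\tau,\qquad \kappa:=e^{2h}-1 .
\]
These functions are supported in $B:=\{|x|<2\}$. Moreover $|h|\lesssim1$, $|F|\lesssim\tau$, and
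\begin{equation}\label{chi}
\hat h=\chi\hat\sigma,\qquad \chi(\eta):=1-\hat\varrho(\eta/\tau),\qquad |\chi(\eta)|\lesssim\min(1,|\eta|^2/\tau^2).
\end{equation}

Let $b\in\R^n$, $\tau\le|b|\le2\tau$, and $\nabla_\pm:=\nabla\pm b$. For $u=e^{b\cdot x-\sigma_\tau}U$ and $u'=e^{-b\cdot x-\sigma_\tau}U'$ we have
\begin{equation}\label{gauge}
\int a\nabla u\cdot\ov{\nabla u'}
=\int e^{2h}(\nabla_+U-FU)\cdot\ov{(\nabla_-U'-FU')}
=\int\nabla_+U\cdot\ov{\nabla_-U'}+\cR(U,U').
\end{equation}
The remainder form $\cR$ involves only the values of $U,U'$ in $B$. Integration by parts gives $\cR=\cR_0+\cR_1$, where
\begin{align}
\cR_0(U,U')&:=\int \big(\Delta\sigma_\tau\,U\ov{U'}+2h\,\nabla_+U\cdot\ov{\nabla_-U'}\big)\,dx,\label{R0}\\
\cR_1(U,U')&:=\int\big((\kappa-2h)\nabla_+U\cdot\ov{\nabla_-U'}-\kappa F\cdot\nabla(U\ov{U'})+e^{2h}|F|^2U\ov{U'}\big)\,dx.\label{R1}
\end{align}
Put $DU:=(U,\tau^{-1}\nabla U)$. We say that a form is \emph{dominated} by a function $\mu\ge0$ if it equals $\int\mu\,\Theta DU\cdot\ov{DU'}\,dx$ for a matrix function $\Theta$ with $|\Theta|\lesssim1$.

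The constant-coefficient part of \eqref{gauge} has the symbol and the characteristic set
\[
p(\xi):=|\xi|^2-|b|^2-2ib\cdot\xi,\qquad \Sigma:=\{p=0\}=\{\xi\perp b,\ |\xi|=|b|\}.
\]
Thus $\Sigma$ is a sphere of dimension $n-2$, with area comparable to $\tau^{n-2}$. Let $X$ be the Hilbert space of those $U$ for which $\hat U$ is a function and
\[
\|U\|_X^2:=(2\pi)^{-n}\int|p||\hat U|^2\,d\xi<\infty .
\]
Since $1/|p|$ is locally integrable, $X\subset H^1_{\rm loc}(\R^n)$. Let $S$ be the unitary Fourier multiplier $p/|p|$ in $X$. Then $(SU,U')_X=\int\nabla_+U\cdot\ov{\nabla_-U'}$ if $U,U'\in H^1(\R^n)$, or if one of them is a compactly supported $H^1$ function.

For $c\in L_2(\Sigma)$ we define the incident wave $\E c:=\int_\Sigma c(\xi)e_\xi\,d\xi$. For a compactly supported distribution or an integrable function $V$, we define the operator $M[V]$ in $L_2(\Sigma)$ by
\[
(M[V]c,c'):=\int_\Sigma\int_\Sigma\hat V(\xi'-\xi)c(\xi)\ov{c'(\xi')}\,d\xi\,d\xi'=\langle V,\E c\,\ov{\E c'}\rangle .
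\]

\begin{lemma}\label{Lbasic}
(i) For fixed $L\ge1$ and all $\rho>0$, the set $\{|\xi|\le L\tau,\ |p|\le\rho\}$ has measure $\lesssim\tau^{n-4}\rho^2$, and the integral of $1/|p|$ over it is $\lesssim\tau^{n-4}\rho$.

(ii) $\|DU\|_{L_2(B)}\lesssim\tau^{-1/2}\|U\|_X$. If $\hat U$ is supported in $\{|p|\ge\rho\}$, $\rho\lesssim\tau^2$, then $\|DU\|_2\lesssim\rho^{-1/2}\|U\|_X$.

(iii) The operator $D\E:L_2(\Sigma)\to L_2(B)$ satisfies $\|D\E\|\lesssim1$ and $\|D\E\|_\Sii^2\lesssim\tau^{n-2}$. Moreover,
\[
\|M[\varphi]\|\lesssim\sup_x(1+|x|)^{n+1}|\varphi(x)|,\qquad \|M[f]\|_\Si\lesssim\tau^{n-2}\|f\|_1 .
\]
\end{lemma}
\begin{proof}
(i) Write $\xi=(\xi_1,\xi'')$ with $\xi_1$ along $b$. The inequality $|p|\le\rho$ gives $|\xi_1|\le\rho/\tau$. For fixed $\xi_1$ it confines $|\xi''|^2$ to an interval of length $2\rho$, and hence $\xi''$ to a set of measure $\lesssim\tau^{n-3}\rho$. The second bound follows by dyadic summation.

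(ii) The second estimate follows from $1+|\xi|^2/\tau^2\lesssim1+|p|/\tau^2$. For the first, cf.\ \cite{HT}, note that $|p|\gtrsim\tau\,{\rm dist}(\cdot,\Sigma)$. As $\Sigma$ has codimension two, the integral of $1/|p|$ over any unit ball is $\lesssim1/\tau$. Take $\varphi\in C_0^\infty$ with $\varphi\ge1_B$, and apply Schur's test with the weight $|p|^{-1/2}$ to the kernel $|p(\xi)|^{-1/2}\hat\varphi(\xi-\eta)|p(\eta)|^{-1/2}$. It gives $\|U\|_{L_2(B)}^2\lesssim\tau^{-1}\|U\|_X^2$. We apply this also to $\tau^{-1}\nabla U$ for the frequencies $|\xi|\le8\tau$, and use the second estimate for the other frequencies.

(iii) The area of $\Sigma$ in any unit ball is $\lesssim1$. Schur's test for $M[\varphi(\cdot-x)]$, with $\varphi$ as above, gives $\|\E c\|_{L_2(x+B)}\lesssim\|c\|$ uniformly in $x$. This implies both operator norm bounds. The Hilbert--Schmidt bound follows from $|De_\xi|\lesssim1$, and the trace norm bound from the factorisation of $M[f]$ through $|f|^{1/2}\E$.
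\end{proof}

Fix a probability density $\nu\in C_0^\infty(1,2)$. Let $\EE$ denote the mean over $b$, where $b/|b|$ is uniformly distributed and $|b|/\tau$ is independent of it with density $\nu$.

\begin{lemma}\label{Lmean}
(i) For $\eta\ne0$, with $p=p(\xi+\eta)$,
\[
\EE\int_\Sigma\frac{d\xi}{|p|}\lesssim\frac{\tau^{n-2}}{|\eta|(\tau+|\eta|)},\qquad
\EE\int_\Sigma\frac{d\xi}{|p|\max(|p|,\tau)}\lesssim\frac{\tau^{n-2}\log\tau}{|\eta|^2(\tau+|\eta|)^2}.
\]
(ii) $\EE\int_\Sigma\int_\Sigma f(\xi'-\xi)\,d\xi\,d\xi'=\int f(k)\omega(k)\,dk$, where
\begin{equation}\label{omega}
\omega(k)=c_n\frac{\tau^{n-2}}{|k|^2}\int t^{n-2}\Big(1-\frac{|k|^2}{4\tau^2t^2}\Big)_+^{(n-4)/2}\nu(t)\,dt,\qquad c_n>0.
\end{equation}
In particular, $\tau^{2-n}|k|^2\omega(k)$ is bounded, vanishes for $|k|>4\tau$, and tends to a positive constant as $\tau\to\infty$ with $k$ fixed.
\end{lemma}
\begin{proof}
(i) We have $p(\xi+\eta)=|\eta|^2+2(\xi-ib)\cdot\eta$, where $(b,\xi)/|b|$ is a uniformly distributed orthonormal pair. The complex variable $z=(\xi-ib)\cdot\eta/(|b||\eta|)$ has a density proportional to $(1-|z|^2)_+^{(n-4)/2}$. After averaging over $|b|$, the variable $p$ has a density $\lesssim(\tau|\eta|)^{-2}$, also for $n=3$. This density is supported in the disc with centre $|\eta|^2$ and radius $4\tau|\eta|$. This gives both bounds for $|\eta|\le8\tau$. For larger $\eta$ we have $|p|\ge|\eta|^2/2$.

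(ii) The measure is invariant under rotations. The angle $\theta$ between $\xi$ and $\xi'$ has a density proportional to $\sin^{n-3}\theta$, and $|k|=2|b|\sin(\theta/2)$. Changing the variable from $\theta$ to $|k|$ gives \eqref{omega}.
\end{proof}

We define operators $R:X\to X$, $Y^\pm:L_2(\Sigma)\to X$ and $M:L_2(\Sigma)\to L_2(\Sigma)$ by
\begin{align*}
(RU,U')_X&=\cR(U,U'),&(Y^+c,U')_X&=\cR(\E c,U'),\\
(Mc,c')&=\cR(\E c,\E c'),&(U,Y^-c')_X&=\cR(U,\E c').
\end{align*}
The operators $Y_0^\pm$ correspond in the same way to $\cR_0$. For any $\theta,\theta'\in\R^n$,
\[
2(i\theta+b)\cdot(-i\theta'-b)=p(\theta)+p(\theta')-|\theta'-\theta|^2 .
\]
Hence
\begin{equation}\label{ker}
\cR_0(e_\theta,e_{\theta'})=-|\eta|^2\hat\sigma(\eta)+\big(p(\theta)+p(\theta')\big)\hat h(\eta),\qquad\eta=\theta'-\theta .
\end{equation}
In particular, $\cR_0(\E c,\E c')=(M[\Delta\sigma]c,c')$. For $\xi\in\Sigma$ put $\beta^+:=\cR_0(e_\xi,e_{\xi+\eta})$ and $\beta^-:=\cR_0(e_{\xi+\eta},e_\xi)$. By \eqref{chi} and the bound $|p(\xi+\eta)-|\eta|^2|\le4\tau|\eta|$,
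\begin{equation}\label{beta}
|\beta^\pm|\lesssim|\eta|\min(|\eta|,\tau)|\hat\sigma(\eta)|,\qquad
\|Y_0^\pm\|_\Sii^2=(2\pi)^{-n}\int_\Sigma\int\frac{|\beta^\pm|^2}{|p(\xi+\eta)|}\,d\eta\,d\xi .
\end{equation}

\section{The Green identity and integral relations}

Consider the equations
\begin{equation}\label{DIE}
(S+R)\psi^+=-Y^+c,\qquad (S+R)^*\psi^-=-Y^-c',\qquad\psi^\pm\in X,
\end{equation}
and put $U^+:=\E c+\psi^+$ and $U^-:=\E c'+\psi^-$. The first equation is the domain integral equation $U^++\mathbf P\cR U^+=\E c$. Here $\mathbf P$ is the volume potential with symbol $1/p$, and $\cR U^+$ is the distribution $\cR(U^+,\cdot)$. By \eqref{gauge}, the operator $e^{b\cdot x-\sigma_\tau}\mathbf Pe^{-b\cdot x-\sigma_\tau}$ serves as a parametrix for $-\nabla\cdot a\nabla$.

Since $p=0$ on $\Sigma$, equations \eqref{DIE} imply
\begin{equation}\label{weak}
\int\nabla_+U^+\cdot\ov{\nabla_-\phi}+\cR(U^+,\phi)=0,\qquad
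\int\nabla_+\phi\cdot\ov{\nabla_-U^-}+\cR(\phi,U^-)=0
\end{equation}
for all compactly supported $\phi\in H^1(\R^n)$. So $e^{\pm b\cdot x-\sigma_\tau}U^\pm$ solve $\nabla\cdot(a\nabla u)=0$ in $\R^n$.

\begin{lemma}\label{Lid}
Let $\Lambda_{a_1}=\Lambda_{a_2}$. Let $\psi^+_1$ solve the first equation \eqref{DIE} for $a_1$, and let $\psi_2^-$ solve the second one for $a_2$. Then
\begin{equation}\label{id}
(M_1c,c')+(\psi_1^+,Y_1^-c')_X=(M_2c,c')+(Y_2^+c,\psi_2^-)_X .
\end{equation}
\end{lemma}
\begin{proof}
Denote by $\cR^{(j)}$ the remainder form of $a_j$, and let $u=e^{b\cdot x-\sigma_{1,\tau}}U_1^+$. Let $\tilde u$ equal $u$ outside $\Omega$, and in $\Omega$ let it be the solution for $a_2$ with trace $\gamma^+u$. The generalised co-normal derivatives of $u$ and $\tilde u$ from $\Omega$ coincide, and $a_1=a_2$ outside $\Omega$. By \eqref{green}, $\tilde u$ solves the equation with coefficient $a_2$ in $\R^n$.

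The function $d:=e^{-b\cdot x+\sigma_{2,\tau}}\tilde u-U_1^+$ belongs to $H^1$ and is supported in $B$. Subtracting the weak equations for $\tilde u$ and $u$ gives
\[
\int\nabla_+d\cdot\ov{\nabla_-\phi}+\cR^{(2)}(d,\phi)=\cR^{(1)}(U_1^+,\phi)-\cR^{(2)}(U_1^+,\phi).
\]
Only the values of $\phi$ in $B$ enter, so we may take $\phi=U_2^-$. The left hand side then vanishes by \eqref{weak}. Hence $\cR^{(1)}(U_1^+,U_2^-)=\cR^{(2)}(U_1^+,U_2^-)$. By \eqref{DIE},
\[
\cR^{(1)}(U_1^+,\psi_2^-)=-(S\psi_1^+,\psi_2^-)_X=\cR^{(2)}(\psi_1^+,U_2^-).
\]
Subtraction leaves $\cR^{(1)}(U_1^+,\E c')=\cR^{(2)}(\E c,U_2^-)$, which is \eqref{id}.
\end{proof}

\begin{remark}\label{Rstab}\rm
We shall not invert $S+R$. Suppose instead that $S+R=\cT+J$, where $\cT$ is invertible and $J$ has finite rank. The solution $\psi=-\cT^{-1}y$ of the stabilised equation solves $(S+R)\psi=-y$ whenever $J\psi=0$. If $y$ depends linearly on $c$, this amounts to at most $\rank J$ linear conditions on $c$. The same applies to the adjoint equation.
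\end{remark}

\section{Stabilised equations for a coefficient in $H^1\cap L_\infty$}\label{S5}

In this section $\sigma\in H^1\cap L_\infty$. Then $F\to\nabla\sigma$ in $L_2$, so the functions $|F|^2$ are uniformly integrable as $\tau\to\infty$. Also $\tau\|h\|_2\to0$, by \eqref{chi} and dominated convergence.

Let $X=X_l\oplus X_h$ be the splitting into the frequencies $|\xi|\le L\tau$ and $|\xi|>L\tau$. The constant $L\ge8$ is fixed in the next proof. By Lemma~\ref{Lbasic}(ii),
\begin{equation}\label{high}
\mu^{1/2}D:X_h\to L_2\quad\mbox{is uniformly bounded if }0\le\mu\lesssim\tau^2 .
\end{equation}

\subsection{The stabilised operator and its right hand sides}

\begin{lemma}\label{LA1}
For large $\tau$ and all $b$, we have $S+R=\cT+J$ with $\|\cT^{-1}\|\lesssim1$ and $\rank J=o(\tau^{n-2})$.
\end{lemma}
\begin{proof}
For $U\in X_h$ we have $\tau\|U\|_2\le L^{-1}\|\nabla U\|_2$ and $\|U\|_X\le2\|\nabla U\|_2$. By \eqref{gauge},
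\[
{\rm Re}\,((S+R)U,U)_X\ge c_0\|\nabla U\|_2^2-C\tau\|U\|_2\|\nabla U\|_2-C\tau^2\|U\|_2^2\ge\tfrac18c_0\|U\|_X^2
\]
if $L$ is large enough, where $c_0>0$ and $C$ depend only on $n$, $\varrho$ and $\|\sigma\|_\infty$. Let $R_{hh}$ be the compression of $R$ to $X_h$, extended by zero to $X_l$. The operator $\cT_0:=S+R_{hh}$ is unitary on $X_l$ and coercive on $X_h$. Hence $\|\cT_0^{-1}\|\lesssim1$.

Let $\sigma_*$ be the mollification of $\sigma$ with parameter $\tau^{1/4}$, so that $|\Delta\sigma_*|\lesssim\tau^{1/2}$. In \eqref{R0} we write $\Delta\sigma_\tau=\Delta\sigma_*+\nabla\cdot(F-\nabla\sigma_*)$ and integrate the last term by parts. This shows that $\cR$ is dominated by $\tau g$, where
\[
g:=\tau|h|+|F-\nabla\sigma_*|+\tau^{-1}|F|^2+\tau^{-1/2}1_B .
\]
Here $g\lesssim\tau$ and $\|g\|_2\to0$. For the third term, this follows from $\tau^{-1}|F|^2\lesssim|F|$ and uniform integrability.

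Thus $R=A^*\Theta A$ with $A=(\tau g)^{1/2}D$. Write $A=A_l+A_h$ according to the splitting of $X$. Then $\|A_h\|\lesssim1$ by \eqref{high}. Up to a unitary map, $A_l$ is the product of the function $(\tau g)^{1/2}$ and a Fourier multiplier bounded by $C1_{\{|\xi|\le L\tau\}}|p|^{-1/2}$. By Lemma~\ref{Lbasic}(i), the fourth power of the weak $L_4$ norm of this multiplier is $\lesssim\tau^{n-4}$. Theorem~\ref{Cwikel} gives, for the singular values,
\[
s_j(A_l)^4\lesssim j^{-1}\tau^2\|g\|_2^2\,\tau^{n-4}.
\]
So for any fixed $\eps\in(0,1)$ we have $A_l=A'+A''$ with $\|A'\|\le\eps$ and $\rank A''\lesssim\eps^{-4}\|g\|_2^2\tau^{n-2}$. Replacing $A_l$ by $A'$ in
\[
R-R_{hh}=A_l^*\Theta A_l+A_l^*\Theta A_h+A_h^*\Theta A_l
\]
gives an operator $R'$ of norm $\lesssim\eps$. The difference $J:=R-R_{hh}-R'$ has rank at most $4\rank A''$. We fix $\eps$ so small that $\|R'\|\|\cT_0^{-1}\|\le1/2$, and put $\cT:=\cT_0+R'$.
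\end{proof}

\begin{lemma}\label{LA2}
(i) There are subspaces $N^\pm\subset L_2(\Sigma)$ of codimension $o(\tau^{n-2})$, and operators $\tilde Y^\pm$ equal to $Y^\pm$ on $N^\pm$, such that $\|\tilde Y^\pm\|_\Sii\le y(b)$ for a measurable function $y$ with $\EE y^2=o(\tau^{n-2})$.

(ii) $\|M-M[\Delta\sigma+|\nabla\sigma|^2]\|_\Si=o(\tau^{n-2})$.
\end{lemma}
\begin{proof}
Let $f:=|F|^21_{\{|F|\le\tau^{1/8}\}}$, and write $\cR(U,U')=\cR_0(U,U')+\int fU\ov{U'}+\cR'(U,U')$. By \eqref{R1}, $\cR'$ is dominated by
\[
\mu:=\tau^2h^2+\tau|h||F|+|F|^21_{\{|F|>\tau^{1/8}\}},\qquad \mu\lesssim\tau^2,\qquad\|\mu\|_1\to0 .
\]
We estimate the three contributions to $Y^\pm$ separately. By \eqref{beta} and Lemma~\ref{Lmean}(i),
\[
\EE\|Y_0^\pm\|_\Sii^2\lesssim\tau^{n-2}\int|\eta|^2\min(1,|\eta|/\tau)|\hat\sigma|^2\,d\eta=o(\tau^{n-2}).
\]
In the same way, the mean square Hilbert--Schmidt norm of the contribution of $f$ is
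\[
\lesssim\tau^{n-3}\int|\hat f|^2|\eta|^{-1}d\eta\lesssim\tau^{n-3}(\|f\|_1^2+\|f\|_2^2)\lesssim\tau^{n-3+1/4}.
\]

For $\cR'$ let $A:=\mu^{1/2}D:X\to L_2$ and $G:=\mu^{1/2}D\E:L_2(\Sigma)\to L_2$. The contribution of $\cR'$ to $Y^+$ is $A^*\Theta G$. Split $A=A_l+A_h$ as before. By Lemma~\ref{Lbasic}(i) and \eqref{high},
\[
\|G\|_\Sii^2+\|A_l\|_\Sii^2\lesssim\tau^{n-2}\|\mu\|_1=o(\tau^{n-2}),\qquad\|A_h\|\lesssim1 .
\]
Let $\Pi$ be the spectral projection of $A_lA_l^*$ for the interval $(1,\infty)$. Then $\rank\Pi\le\|A_l\|_\Sii^2$ and $\|A^*(I-\Pi)\|\lesssim1$. We put $N^+:=\ker(\Pi\Theta G)$, and define $\tilde Y^+$ by replacing $A^*\Theta G$ with $A^*(I-\Pi)\Theta G$. The latter operator has Hilbert--Schmidt norm $\lesssim\|G\|_\Sii$. For the sign $-$ we use $\Theta^*$ in place of $\Theta$. This proves (i).

Finally, $M=M[\Delta\sigma]+M[f]+G^*\Theta G$ and $f\to|\nabla\sigma|^2$ in $L_1$. So (ii) follows from Lemma~\ref{Lbasic}(iii).
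\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem~\ref{TA}]
Let
\[
c\in N_1^+\cap N_2^+\cap\ker(J_1\cT_1^{-1}\tilde Y_1^+),\qquad
c'\in N_1^-\cap N_2^-\cap\ker(J_2^*(\cT_2^*)^{-1}\tilde Y_2^-).
\]
Both subspaces have codimension at most $r_\tau$, where $r_\tau=o(\tau^{n-2})$ does not depend on $b$. By Remark~\ref{Rstab}, the functions $\psi_1^+=-\cT_1^{-1}\tilde Y_1^+c$ and $\psi_2^-=-(\cT_2^*)^{-1}\tilde Y_2^-c'$ solve \eqref{DIE}. Lemma~\ref{Lid} gives
\begin{equation}\label{comp}
((M_1-M_2)c,c')=(\cT_1^{-1}\tilde Y_1^+c,\tilde Y_1^-c')_X-(\cT_2^{-1}\tilde Y_2^+c,\tilde Y_2^-c')_X .
\end{equation}
The right hand side is the form of an operator with trace norm $\lesssim y_1(b)^2+y_2(b)^2$.

Put $V:=\Delta m+\nabla\sigma_+\cdot\nabla m$. By Lemma~\ref{LA2}(ii), $\|M_1-M_2-M[V]\|_\Si=o(\tau^{n-2})$. Given $\eps>0$, write $V=V'+V''$, where $\|V''\|_1\le\eps$ and $V'-\Delta m$ is bounded and compactly supported. Since $m\in H^1$ and $n\ge3$, Lemma~\ref{Lmean}(ii) gives
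\[
\EE\|M[V']\|_\Sii^2\lesssim\tau^{n-2}\int|\hat V'(k)|^2|k|^{-2}\,dk=C_\eps\tau^{n-2}.
\]
By \eqref{comp} and Lemma~\ref{Ltrace}, applied to $M[V']$, we have for each $b$
\[
\|M[V]\|_\Si\lesssim y_1^2+y_2^2+o(\tau^{n-2})+\eps\tau^{n-2}+r_\tau^{1/2}\|M[V']\|_\Sii .
\]
We take the mean, let $\tau\to\infty$, and then let $\eps\to0$. This yields $\EE\|M[V]\|_\Si=o(\tau^{n-2})$.

For $\varphi\in C_0^\infty(\R^n)$, Lemmas~\ref{Lmean}(ii) and \ref{Lbasic}(iii) now give
\[
\Big|\int\ov{\hat\varphi}\,\hat V\omega\,dk\Big|=\big|\EE\tr(M[\varphi]^*M[V])\big|\lesssim\EE\|M[V]\|_\Si=o(\tau^{n-2}).
\]
By dominated convergence, $\int\ov{\hat\varphi}\,\hat V|k|^{-2}dk=0$. Taking $\varphi=\Delta\varphi_0$ with arbitrary $\varphi_0\in C_0^\infty$, we obtain $V=0$, that is,
\begin{equation}\label{meq}
\Delta m+\nabla\sigma_+\cdot\nabla m=0 .
\end{equation}
The second term is in $L_1$, so by mollification \eqref{meq} can be tested with the compactly supported function $e^{\sigma_+}m\in H^1\cap L_\infty$. The result is $\int e^{\sigma_+}|\nabla m|^2dx=0$. Hence $m=0$.
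\end{proof}

\section{Stabilised equations for a H\"older coefficient}

In this section $n\ge4$, $\alpha=5/6$ and $\sigma\in C^{0,\alpha}$. The letter $\eps$ denotes an arbitrarily small positive exponent, which may change from line to line. We have
\[
|h|\lesssim\tau^{-\alpha},\qquad |F|\lesssim\tau^{1-\alpha},\qquad|\Delta\sigma_\tau|\lesssim\tau^{2-\alpha},\qquad
\int_{|\eta|\ge\lambda}|\hat\sigma|^2d\eta\lesssim\lambda^{-2\alpha}.
\]
So $\cR_0$ and $\cR$ are dominated by $\tau^{2-\alpha}1_B$, and $\cR_1$ is dominated by $\tau^{2-2\alpha}1_B$.

Since $\nabla\sigma$ need not be in $L_2$, the term of the amplitude that is quadratic in $\sigma$ may now grow with $\tau$. We compute it, use it to improve the regularity of $m$, and only then pass to the limit.

\subsection{The stabilised operator and the quadratic term}

\begin{lemma}\label{LB1}
For large $\tau$, we have $S+R=\cT+J$ with $\|\cT^{-1}\|\le2$ and $\rank J\le r(b)$, where $r$ is measurable and $\EE r\lesssim\tau^{n-4\alpha+\eps}$.
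\end{lemma}
\begin{proof}
Let $\rho_j=2^j\tau$. We split $X$ into the frequency blocks $X_0$, where $|p|\le\tau$, and $X_j$, where $\rho_{j-1}<|p|\le\rho_j$. We stop when $\rho_j$ reaches $\tau^2$, and put all remaining frequencies into the last block. There are $O(\log\tau)$ blocks, and $\|DU\|_{L_2(B)}\lesssim\rho_j^{-1/2}\|U\|_X$ on $X_j$ by Lemma~\ref{Lbasic}(ii).

The form $\cR_1$ has norm $\lesssim\tau^{1-2\alpha}$ on $X$. If $\rho_j\rho_l\ge\tau^{4-2\alpha+\eps}$, the form $\cR_0$ has norm $\lesssim\tau^{-\eps/2}$ on $X_j\times X_l$. For the remaining pairs, $\rho_j,\rho_l\le\tau^{3-2\alpha+\eps}=o(\tau^2)$. On such a pair, the terms with $\hat h$ in \eqref{ker} define a form of norm
\[
\lesssim\tau^{-\alpha}\big((\rho_j/\rho_l)^{1/2}+(\rho_l/\rho_j)^{1/2}\big)\lesssim\tau^{1-2\alpha+\eps}.
\]
Hence $\|R-R'\|\to0$, where $R'$ consists of the terms $-|\eta|^2\hat\sigma(\eta)$ of \eqref{ker} on the remaining pairs.

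The squared Hilbert--Schmidt norm of one block of $R'$ is at most a constant times
\[
\int_{|\eta|\lesssim\tau}|\eta|^4|\hat\sigma(\eta)|^2\int\frac{1_{\{|p(\theta)|\le\rho_j,\ |p(\theta+\eta)|\le\rho_l\}}}{|p(\theta)||p(\theta+\eta)|}\,d\theta\,d\eta .
\]
By rotation invariance, averaging the inner integral over the direction of $b$ is the same as averaging it over the direction of $\eta$. We have $p(\theta+\eta)=p(\theta)+|\eta|^2+2(\theta-ib)\cdot\eta$. The vectors $\theta$ and $b$ are almost orthogonal and have lengths comparable to $\tau$. Since $n\ge4$, the variable $p(\theta+\eta)$ therefore has a density $\lesssim(\tau|\eta|)^{-2}$. By Lemma~\ref{Lbasic}(i), the mean of the inner integral is $\lesssim\tau^{n-6}\rho_j\rho_l|\eta|^{-2}$. Thus
\[
\EE\|R'\|_\Sii^2\lesssim(\log\tau)^2\,\tau^{n-6}\,\tau^{4-2\alpha+\eps}\,\tau^{2-2\alpha}\lesssim\tau^{n-4\alpha+2\eps}.
\]
Let $J$ be the part of $R'$ with singular values above $1/4$. Then $\rank J\le r:=16\|R'\|_\Sii^2$, and $\cT:=S+R-J$ satisfies $\|\cT-S\|\le1/2$.
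\end{proof}

We introduce the operators
\[
\Gamma:=(Y_0^-)^*S^{-1}Y_0^+,\qquad
\Xi:=M\big[\Delta\sigma+|F|^2+\Delta(h^2)+2\nabla\cdot(hF)\big]-\Gamma .
\]

\begin{lemma}\label{LB2}
If $\Lambda_{a_1}=\Lambda_{a_2}$, then $\EE\|\Xi_1-\Xi_2\|_\Si\lesssim\tau^{n-2}\tau^{3-4\alpha+\eps}$.
\end{lemma}
\begin{proof}
Put
\begin{align*}
\Psi^+&:=-S^{-1}Y_0^+,&Z^+&:=Y^+-Y_0^++R\Psi^+,\\
\Psi^-&:=-(S^*)^{-1}Y_0^-,&Z^-&:=Y^--Y_0^-+R^*\Psi^- .
\end{align*}
We regard $D\Psi^\pm$ as operators into $L_2(B)$. For the frequencies with $|p|\le\tau$ we use Lemma~\ref{Lbasic}(ii), and for the others Plancherel's theorem. With \eqref{beta} and Lemma~\ref{Lmean}(i) this gives
\begin{multline}\label{Psi}
\EE\|D\Psi^\pm\|_\Sii^2\lesssim\EE\int_\Sigma\int\frac{(1+|\eta|/\tau)^2|\beta^\pm|^2}{|p|\max(|p|,\tau)}\,d\eta\,d\xi\\
\lesssim\tau^{n-4}\log\tau\int\min(|\eta|,\tau)^2|\hat\sigma|^2d\eta\lesssim\tau^{n-2}\tau^{-2\alpha+\eps}.
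\end{multline}
By Lemma~\ref{Lbasic}(ii),
\begin{equation}\label{Z}
\|Z^\pm\|_\Sii\lesssim\tau^{-1/2}\big(\tau^{2-2\alpha}\|D\E\|_\Sii+\tau^{2-\alpha}\|D\Psi^\pm\|_\Sii\big).
\end{equation}
The mean square of the right hand side is $\lesssim\tau^{n-2}\tau^{3-4\alpha+\eps}$.

We have $Y^+=Z^+-(S+R)\Psi^+$ and $Y^-=Z^--(S+R)^*\Psi^-$. By Remark~\ref{Rstab}, the functions
\[
\psi^+=\Psi^+c-\cT^{-1}Z^+c,\qquad\psi^-=\Psi^-c'-(\cT^*)^{-1}Z^-c'
\]
solve \eqref{DIE}, provided $c$ and $c'$ each satisfy at most $r(b)$ linear conditions. For the first of them,
\begin{multline}\label{expand}
(\psi^+,Y^-c')_X=(\psi^+,Z^-c')_X+(Y^+c,\Psi^-c')_X\\
=-(\Gamma c,c')+\cR_1(\Psi^+c,\E c')+\cR_1(\E c,\Psi^-c')+\cR(\Psi^+c,\Psi^-c')-(\cT^{-1}Z^+c,Z^-c')_X .
\end{multline}
The symmetric computation shows that $(Y^+c,\psi^-)_X$ equals the same last expression. By \eqref{Psi} and \eqref{Z}, its second, third and fourth terms have mean trace norm $\lesssim\tau^{n-2}\tau^{2-3\alpha+\eps}$, and its last term has mean trace norm $\lesssim\tau^{n-2}\tau^{3-4\alpha+\eps}$. Here the trace norms are bounded, for each $b$, by the products of the Hilbert--Schmidt norms estimated above.

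Up to a form dominated by $\tau^{2-3\alpha}1_B$, the form $\cR_1$ equals
\[
\int\big(2h^2\nabla_+U\cdot\ov{\nabla_-U'}-2hF\cdot\nabla(U\ov{U'})+|F|^2U\ov{U'}\big)\,dx .
\]
On incident waves $2\nabla_+U\cdot\ov{\nabla_-U'}=\Delta(U\ov{U'})$, so this form gives the quadratic terms in $\Xi+\Gamma$. Hence $\|M-\Xi-\Gamma\|_\Si\lesssim\tau^{n-2}\tau^{2-3\alpha}$. Note that $2-3\alpha<3-4\alpha$.

By Lemma~\ref{Lid}, the form of $\Xi_1-\Xi_2$ thus agrees, on subspaces of codimension at most $r_1(b)+r_2(b)$, with the form of an operator whose trace norm has a majorant of mean $\lesssim\tau^{n-2}\tau^{3-4\alpha+\eps}$.

It remains to estimate $\|\Xi\|_\Sii$. Lemma~\ref{Lmean}(ii) gives $\EE\|M[\Delta\sigma]\|_\Sii^2\lesssim\tau^{n-2}\tau^{2-2\alpha}$. The quadratic terms have Hilbert--Schmidt norm $\lesssim\tau^{2-2\alpha}\|D\E\|\|D\E\|_\Sii$. Since $(\Gamma c,c')=-\cR_0(\Psi^+c,\E c')$, we have $\|\Gamma\|_\Sii\lesssim\tau^{2-\alpha}\|D\E\|\|D\Psi^+\|_\Sii$. Therefore $\EE\|\Xi\|_\Sii^2\lesssim\tau^{n-2}\tau^{4-4\alpha+\eps}$. By Lemma~\ref{LB1},
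\[
\EE\big[(r_1+r_2)^{1/2}\|\Xi_1-\Xi_2\|_\Sii\big]\lesssim\tau^{n-2}\tau^{3-4\alpha+\eps},
\]
and Lemma~\ref{Ltrace} completes the proof.
\end{proof}

For $0<|k|\le\tau/2$ and $\eta\in\R^n$, we write $\eta':=k-\eta$ and $w:=-\eta\cdot\eta'$, and denote by $\eta_\perp$ the component of $\eta$ orthogonal to $k$. Let $\EE_k$ be the conditional mean, given $\xi'-\xi=k$, for the measure in Lemma~\ref{Lmean}(ii).

Under this condition $\xi=-k/2+\xi_\perp$, where $|\xi_\perp|=\ell:=(|b|^2-|k|^2/4)^{1/2}$. The directions of $b$ and $\xi_\perp$ form a uniformly distributed orthonormal pair in $k^\perp$. The variable $t=|b|/\tau$ is independent of this pair, and its density is proportional to the integrand in \eqref{omega}. The projection of $\eta$ on the plane of the pair has length $q|\eta_\perp|$, where the law of $q$ depends only on $n$, and $0<q\le1$ almost surely.

\begin{lemma}\label{LB3}
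Let $\hat\varphi\in C_0^\infty(\{0<|k|<\tau/2\})$. Then
\begin{equation}\label{meanXi}
\EE\tr\big(M[\varphi]^*(\Xi_1-\Xi_2)\big)=\int\ov{\hat\varphi}\,\omega\Big[-|k|^2\hat m(k)+(2\pi)^{-n}\int N\,\hat m(\eta)\hat\sigma_+(\eta')\,d\eta\Big]dk,
\end{equation}
where $N:=w-|\eta|^2|\eta'|^2\mathcal G$ and
\begin{equation}\label{G}
\mathcal G(\eta,k):=\EE_k\frac1{p(\xi+\eta)}=\EE_k\frac{{\rm sgn}(w)\,1_{\{|w|>2q|\eta_\perp|\ell\}}}{(w^2+q^2|\eta_\perp|^2|k|^2)^{1/2}} .
\end{equation}
\end{lemma}
\begin{proof}
Put $\rho=q|\eta_\perp|$. Rotating the pair within its plane by an angle $\theta$, we can write
\[
p:=p(\xi+\eta)=w+2\rho(\ell\cos\theta-i|b|\sin\theta).
\]
The mean of $p$ over $\theta$ is $w$. The mean of $1/p$ is
\[
\frac1{2\pi i}\oint_{|z|=1}\frac{dz}{\rho(\ell-|b|)z^2+wz+\rho(\ell+|b|)} .
\]
The denominator has a negative leading coefficient, the discriminant $w^2+\rho^2|k|^2$, and the values $2\rho\ell\pm w$ at $z=\pm1$. So it has no root in the unit disc if $|w|<2\rho\ell$, and exactly one if $|w|>2\rho\ell$. The residue theorem gives \eqref{G}.

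Write $\chi=\chi(\eta)$ and $\chi'=\chi(\eta')$. By \eqref{ker}, the kernel of $\Gamma$ at $(\xi,\xi')$ is
\[
(2\pi)^{-n}\int\frac{(|\eta|^2-\chi p)(|\eta'|^2-\chi'p)}{p}\,\hat\sigma(\eta)\hat\sigma(\eta')\,d\eta .
\]
This integral converges absolutely in the mean, by \eqref{beta} and the Cauchy--Schwarz inequality. The conditional mean of the fraction is
\begin{equation}\label{s1}
|\eta|^2|\eta'|^2\mathcal G-\chi'|\eta|^2-\chi|\eta'|^2+\chi\chi'w .
\end{equation}
The Fourier transform of $|F|^2+\Delta(h^2)+2\nabla\cdot(hF)$ at $k$ is an integral of the same form with the symbol
\begin{equation}\label{s2}
(1-\chi)(1-\chi')w-\chi\chi'|k|^2-\chi(1-\chi')k\cdot\eta'-\chi'(1-\chi)k\cdot\eta .
\end{equation}
Since $|\eta|^2=w+k\cdot\eta$, $|\eta'|^2=w+k\cdot\eta'$ and $|k|^2=k\cdot\eta+k\cdot\eta'$, the difference of \eqref{s2} and \eqref{s1} equals $N$. Finally, $N$ is symmetric in $\eta$ and $\eta'$, so the difference of the quadratic terms for $\sigma_1$ and $\sigma_2$ has the stated form.
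\end{proof}

\subsection{Gain of regularity and uniqueness}

Let $m=\sum_\lambda m_\lambda$, $\lambda=1,2,4,\dots$, be a smooth dyadic decomposition. For $\lambda\ge2$ we have $\hat m_\lambda=\vartheta(\cdot/\lambda)\hat m$, with a real function $\vartheta$ supported in $1/2\le|\eta|\le2$.

\begin{lemma}\label{LB4}
Let $\Lambda_{a_1}=\Lambda_{a_2}$ and $5/6\le s\le7/6$. If $\|m_\lambda\|_2\lesssim\lambda^{-s}$ for all $\lambda$, then $\|m_\lambda\|_2\lesssim\lambda^{-s-1/13}$ for all $\lambda$.
\end{lemma}
\begin{proof}
Let $K$ be large and dyadic, and let $\tau=K^{6s-2}\ge K^3$. In \eqref{meanXi} we take
\[
\hat\varphi(k)=\vartheta(k/K)^2\,\hat m(k)\,\frac{\tau^{n-2}}{|k|^2\omega(k)} .
\]
The last factor is a fixed smooth function of $k/\tau$ near the origin. As $m\in C^{0,\alpha}$ has compact support, $|\varphi(x)|\lesssim K^{-\alpha}(1+|x|)^{-n-1}$. Hence $\|M[\varphi]\|\lesssim K^{-\alpha}$. The term $-|k|^2\hat m$ contributes $-(2\pi)^n\tau^{n-2}\|m_K\|_2^2$. We estimate the inner integral of \eqref{meanXi} on $K/2\le|k|\le2K$, inserting the dyadic decomposition of $m$.

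\emph{Frequencies $16K\le\lambda\le64\tau$.} Here $w$ is comparable to $\lambda^2$. We may replace $\sigma_+$ by its smooth localisation to frequencies comparable to $\lambda$, which has $L_\infty$ norm $\lesssim\lambda^{-\alpha}$. The term $w/\lambda^2$ is a fixed smooth function of $(\eta/\lambda,k/\lambda)$.

For the term with $\mathcal G$, fix $q$ and average only over $|b|$ in \eqref{G}. The indicator function is then replaced by $\Phi\big(w/(2q|\eta_\perp|\tau),k/\tau\big)$, where $\Phi(x,k/\tau)$ is the conditional probability that $\ell<x\tau$. The function $\Phi$ is smooth, vanishes for $x\le1/2$, and equals one for $x\ge2$. Let $\Pi_k$ and $\Pi_\eta$ be the matrices of the orthogonal projections on the lines through $k$ and $\eta$, and put
\[
z:=\frac{q\tau}{\sqrt2\,\lambda}(\Pi_k-\Pi_\eta)\in\R^{n\times n},\qquad\mbox{so that}\quad q|\eta_\perp|\tau=|z||\eta|\lambda ,
\]
where $|z|$ is the Euclidean norm. For fixed $q$, the quantity $\lambda^{-2}|\eta|^2|\eta'|^2\mathcal G$ becomes
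\[
\frac{|\eta|^2|\eta'|^2}{\lambda^2}\,\Phi\Big(\frac{w}{2|z||\eta|\lambda},\frac k\tau\Big)\Big(w^2+|z|^2|\eta|^2\lambda^2\frac{|k|^2}{\tau^2}\Big)^{-1/2}.
\]
This is a fixed smooth function of $(z,\eta/\lambda,k/\lambda,k/\tau)$ with compact support in $z$. We cut it off in the other variables and apply Fourier inversion. Each exponential is the product of a unimodular function of $k$ and a unimodular function of $\eta$. By Lemma~\ref{Lbil}, the contribution of $m_\lambda$ has $L_2$ norm $\lesssim\lambda^{2-\alpha-s}$, uniformly in $q$.

\emph{Frequencies $\lambda>64\tau$.} Now the indicator function in \eqref{G} equals one. Since $|\eta|^2|\eta'|^2=w^2+|\eta_\perp|^2|k|^2$, we get
\[
N=w\,\EE_k\Big[1-\frac{1+x}{(1+q^2x)^{1/2}}\Big],\qquad x=\frac{|\eta|^2|k|^2-(\eta\cdot k)^2}{w^2}.
\]
The bracket vanishes at $x=0$. So $N/K^2$ is a fixed smooth function of $(\eta/\lambda,k/K,k/\lambda)$, and Lemma~\ref{Lbil} gives the bound $K^2\lambda^{-\alpha-s}$. The sum over both ranges of $\lambda$ is $\lesssim\tau^{2-\alpha-s+\eps}$.

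\emph{Frequencies $\lambda<16K$.} Let $m^\flat$ be the sum of these $m_\lambda$. We may replace $\sigma_+$ by a smooth localisation $\sigma^\flat$ to frequencies $\lesssim K$. The term with $w$ is the Fourier transform of $\nabla m^\flat\cdot\nabla\sigma^\flat$, whose $L_2$ norm is $\lesssim K^{1-\alpha+\eps}(K^{1-s}+1)$. The term with $\mathcal G$ contributes $-\EE\tr(M[\varphi]^*\Gamma^\flat)$ to \eqref{meanXi}, where $\Gamma^\flat$ has the kernel
\[
(2\pi)^{-n}\int\frac{|\eta|^2\hat m^\flat(\eta)\,|\eta'|^2\hat\sigma^\flat(\eta')}{p(\xi+\eta)}\,d\eta .
\]
Like $\Gamma$, it factors through two Hilbert--Schmidt operators. Lemma~\ref{Lmean}(i) gives
\begin{equation}\label{low}
\EE\|\Gamma^\flat\|_\Si\lesssim\tau^{n-3}\int|\eta|^3\big(|\hat m^\flat|^2+|\hat\sigma^\flat|^2\big)\,d\eta\lesssim\tau^{n-3}K^{3-2\alpha}.
\end{equation}

Collecting these bounds and using Lemma~\ref{LB2} for the left hand side of \eqref{meanXi}, we obtain
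\[
\|m_K\|_2^2\lesssim K^{\eps}\Big[\|m_K\|_2K^{-2}\big(\tau^{2-\alpha-s}+K^{2-\alpha-s}+K^{1-\alpha}\big)+K^{-\alpha}\big(\tau^{3-4\alpha}+\tau^{-1}K^{3-2\alpha}\big)\Big].
\]
We insert $\alpha=5/6$ and $\tau=K^{6s-2}$. Then
\[
K^{-2}\tau^{2-\alpha-s}=K^{-s-1/6-6(s-5/6)^2},\qquad K^{-\alpha}\tau^{3-4\alpha}=K^{-2s-1/6}.
\]
Also $K^{-\alpha-s}+K^{-1-\alpha}\lesssim K^{-s-2/3}$ and $\tau^{-1}K^{3-3\alpha}=K^{5/2-6s}\le K^{-2s-5/6}$. Hence $\|m_K\|_2\lesssim K^{-s-1/12+\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TB}]
Initially $\|m_\lambda\|_2\lesssim\lambda^{-5/6}$. Finitely many applications of Lemma~\ref{LB4} give $\|m_\lambda\|_2\lesssim\lambda^{-s}$ with some $s>7/6=2-\alpha$. In particular $m\in H^1$, and $\int|\eta|^2|\hat m(\eta)||\hat\sigma_+(k-\eta)|\,d\eta$ is locally bounded in $k$.

We now fix $\hat\varphi\in C_0^\infty(\R^n\setminus\{0\})$, divide \eqref{meanXi} by $\tau^{n-2}$, and let $\tau\to\infty$. The left hand side tends to zero by Lemma~\ref{LB2}. In the term with $\mathcal G$, the bounded frequencies give a vanishing contribution, as in \eqref{low}. For large $|\eta|$, formula \eqref{G} shows that $|\eta|^2|\eta'|^2|\mathcal G|\lesssim|\eta|^2$, and that $\mathcal G\to0$ if $\eta_\perp\ne0$. By dominated convergence,
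\[
-|k|^2\hat m(k)+(2\pi)^{-n}\int w\,\hat m(\eta)\hat\sigma_+(\eta')\,d\eta=0\qquad\mbox{for almost every }k.
\]
This is equation \eqref{meq}, with the product defined by the absolutely convergent convolution.

Choose $\alpha'\in(1/2,\alpha)$ with $\alpha'+s>2$. Let $\sigma^\delta$ be mollifications of $\sigma_+$, so that $f:=\sigma^\delta-\sigma_+\to0$ in $C^{0,\alpha'}$ as $\delta\to0$. By \eqref{meq}, $\Delta m+\nabla\sigma^\delta\cdot\nabla m=\nabla f\cdot\nabla m$. The dyadic piece of this product at frequency $K$ has $L_2$ norm
\[
\lesssim\|f\|_{C^{0,\alpha'}}\Big(K^{1-\alpha'}\|\nabla m\|_2+\sum_{\lambda\gtrsim K}\lambda^{2-\alpha'-s}\Big)\lesssim\|f\|_{C^{0,\alpha'}}K^{1-\alpha'} .
\]
So the product tends to zero in $H^{-1/2}$. The functions $e^{\sigma^\delta}m$ are bounded in $C^{0,\alpha}$ and have a common compact support, so they are bounded in $H^{1/2}$. Therefore
\[
\int e^{\sigma^\delta}|\nabla m|^2dx=-\big\langle\Delta m+\nabla\sigma^\delta\cdot\nabla m,\;e^{\sigma^\delta}m\big\rangle\to0,
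\]
and $m=0$.
\end{proof}

\section{Auxiliary assertions}

The first assertion is Cwikel's theorem \cite{Cw}, which we use with exponent $4$.

\begin{theorem}\label{Cwikel}
Let $2<q<\infty$, $f\in L_q(\R^n)$ and $\|g\|_{q,\infty}^q:=\sup_{t>0}t^q|\{|g|>t\}|<\infty$. Then $f(x)g(-i\nabla)$ is compact in $L_2(\R^n)$, and its singular values satisfy $s_j\le C_{n,q}\,j^{-1/q}\|f\|_q\|g\|_{q,\infty}$.
\end{theorem}

\begin{lemma}\label{Ltrace}
Let $A$ be a Hilbert--Schmidt operator and $A'$ a trace class operator in a Hilbert space. Suppose that $(Ac,c')=(A'c,c')$ for all $c\in N$, $c'\in N'$, where $N$ and $N'$ are closed subspaces of codimension at most $r$. Then
\[
\|A\|_\Si\le\|A'\|_\Si+2r^{1/2}\|A\|_\Sii .
\]
\end{lemma}
\begin{proof}
Let $P$ and $P'$ be the orthogonal projections on $N$ and $N'$. Then $A=P'A'P+(I-P')AP+A(I-P)$, and $I-P$, $I-P'$ have Hilbert--Schmidt norms at most $r^{1/2}$.
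\end{proof}

\begin{lemma}\label{Lbil}
Let $u\in L_2$, $v\in L_2\cap L_\infty$, and let $E\subset\R^n$ be measurable. Suppose that $N(\eta,k)=\int f_y(k)g_y(\eta)\,d\mu(y)$ for $k\in E$ and $\eta\in{\rm supp}\,\hat u$, where $|f_y|,|g_y|\le1$ and the complex measure $\mu$ has finite total variation $\|\mu\|$. Then
\[
\Big\|\int N(\eta,k)\hat u(\eta)\hat v(k-\eta)\,d\eta\Big\|_{L_2(E)}\le C_n\|\mu\|\,\|u\|_2\|v\|_\infty .
\]
\end{lemma}
\begin{proof}
For each $y$, the integral of $g_y(\eta)\hat u(\eta)\hat v(k-\eta)$ is a constant multiple of the Fourier transform of $v\,g_y(-i\nabla)u$. Plancherel's theorem and Minkowski's inequality give the estimate.
\end{proof}

\section*{Concluding remarks}

The Calder\'on problem on a bounded Lipschitz domain was reduced to a family of domain integral equations, stabilised by finite-dimensional perturbations. The perturbations restrict the incident waves to subspaces whose codimension is too small to affect the normalised trace of the scattering amplitude. This gave uniqueness for coefficients in $H^1\cap L_\infty$ when $n\ge3$, and in $C^{0,5/6}$ when $n\ge4$.

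The exponent $5/6$ was chosen for simple arithmetic and is not claimed to be optimal. Our estimates do not reach the H\"older exponents $\alpha\le3/4$, and they do not answer the question of \cite{Hol} about the whole range $\alpha>1/2$. Stability estimates and a reconstruction procedure are also not considered here.

\begin{thebibliography}{99}
\bibitem{AP} K.~Astala, L.~P\"aiv\"arinta, Calder\'on's inverse conductivity problem in the plane, \emph{Ann. of Math.} 163 (2006), 265--299.
\bibitem{Hol} \emph{Boundary measurements and unique continuation for scalar H\"older conductivities}, preprint, arXiv:2612.10207 (2026).
\bibitem{Br96} R.~M.~Brown, Global uniqueness in the impedance-imaging problem for less regular conductivities, \emph{SIAM J. Math. Anal.} 27 (1996), 1049--1056.
\bibitem{Br01} R.~M.~Brown, Recovering the conductivity at the boundary from the Dirichlet to Neumann map: a pointwise result, \emph{J. Inverse Ill-Posed Probl.} 9 (2001), 567--574.
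\bibitem{BT} R.~M.~Brown, R.~H.~Torres, Uniqueness in the inverse conductivity problem for conductivities with $3/2$ derivatives in $L^p$, $p>2n$, \emph{J. Fourier Anal. Appl.} 9 (2003), 563--574.
\bibitem{Cal} A.~P.~Calder\'on, On an inverse boundary value problem, in: \emph{Seminar on Numerical Analysis and its Applications to Continuum Physics}, Rio de Janeiro, 1980, 65--73.
\bibitem{CR} P.~Caro, K.~M.~Rogers, Global uniqueness for the Calder\'on problem with Lipschitz conductivities, \emph{Forum Math. Pi} 4 (2016), e2.
\bibitem{Cw} M.~Cwikel, Weak type estimates for singular values and the number of bound states of Schr\"odinger operators, \emph{Ann. of Math.} 106 (1977), 93--100.
\bibitem{Fad} L.~D.~Faddeev, Growing solutions of the Schr\"odinger equation, \emph{Dokl. Akad. Nauk SSSR} 165 (1965), 514--517.
\bibitem{Hab} B.~Haberman, Uniqueness in Calder\'on's problem for conductivities with unbounded gradient, \emph{Comm. Math. Phys.} 340 (2015), 639--659.
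\bibitem{HT} B.~Haberman, D.~Tataru, Uniqueness in Calder\'on's problem with Lipschitz conductivities, \emph{Duke Math. J.} 162 (2013), 497--516.
\bibitem{HKL} S.~Ham, Y.~Kwon, S.~Lee, Uniqueness in the Calder\'on problem and bilinear restriction estimates, \emph{J. Funct. Anal.} 281 (2021).
\bibitem{Mik} S.~E.~Mikhailov, \emph{Analysis of segregated boundary-domain integral equations for BVPs with non-smooth coefficient on Lipschitz domains}, arXiv preprint, October 2017.
\bibitem{Nach} A.~I.~Nachman, Reconstructions from boundary measurements, \emph{Ann. of Math.} 128 (1988), 531--576.
\bibitem{Nov} R.~G.~Novikov, Multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$, \emph{Funct. Anal. Appl.} 22 (1988), 263--272.
\bibitem{PPU} L.~P\"aiv\"arinta, A.~Panchenko, G.~Uhlmann, Complex geometrical optics solutions for Lipschitz conductivities, \emph{Rev. Mat. Iberoam.} 19 (2003), 57--72.
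\bibitem{PV} F.~Ponce-Vanegas, The bilinear strategy for Calder\'on's problem, \emph{Rev. Mat. Iberoam.} 37 (2021), 2119--2160.
\bibitem{SU} J.~Sylvester, G.~Uhlmann, A global uniqueness theorem for an inverse boundary value problem, \emph{Ann. of Math.} 125 (1987), 153--169.
\end{thebibliography}

\end{document}
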